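\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\def\BZ{\mathbb{Z}} \def\BQ{\mathbb{Q}} \def\BA{\mathbb{A}}
\def\CO{\mathcal{O}} \def\CK{\mathcal{K}} \def\CH{\mathcal{H}}
\def\CE{\mathcal{E}} \def\CU{\mathcal{U}}
\def\Qpb{\overline{\mathbb{Q}}_p}
\def\GL{\mathrm{GL}} \def\PGL{\mathrm{PGL}} \def\SL{\mathrm{SL}}
\def\Gal{\mathrm{Gal}} \def\Sym{\mathrm{Sym}} \def\Fil{\mathrm{Fil}}
\def\ord{\mathrm{ord}} \def\av{\mathrm{av}} \def\ind{\mathrm{ind}}
\def\LP{\mathrm{LP}} \def\Col{\mathrm{Col}} \def\diag{\mathrm{diag}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

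\begin{document}

\title{Nonvanishing of cyclotomic twists of modular forms over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rohrlich proved that the central $L$-value of an elliptic modular form is nonzero for all but finitely many twists by Dirichlet characters of $p$-power conductor. For Hilbert modular forms of weight at least $4$, bounded $p$-adic $L$-functions give the same conclusion at ordinary primes. We prove it without ordinarity, over an arbitrary number field, at every odd good prime that splits completely.
\end{abstract}

Key words: central $L$-values, Hilbert modular forms, cyclotomic twists, Wach modules.

MSC classification code: 11F67, 11R23

\section*{Introduction}

A basic expectation of cyclotomic Iwasawa theory is that a central $L$-value vanishes for only finitely many twists by characters of $p$-power conductor. There are two standard ways to approach it. One averages the twisted values over a Galois orbit. The other interpolates them by a nonzero bounded $p$-adic analytic function, which can have only finitely many zeros.

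By the first method Rohrlich \cite{Ro84,Ro88} settled the case of elliptic modular forms. A form on $\GL_2$ over a field of degree $d$ has an $L$-function of degree $2d$ over $\BQ$, and for $d\geq 2$ the Galois orbits are too small for the known estimates. If the conductor is allowed to be arbitrary, infinitely many nonvanishing Dirichlet twists were found by Luo \cite{Luo} in degree $3$ and by Radziwi\l\l\ and Yang \cite{RY} in degree $4$. Rohrlich's theorem over number fields \cite{Ro89} produces Hecke characters that need not come from $\BQ$.

The second method works in any degree, provided that there is a critical value away from the centre. Dimitrov, Januszewski and Raghuram \cite{DJR} used it for Hilbert modular forms, and more generally for forms on $\GL_{2n}$ with a Shalika model. It requires the form to be ordinary at $p$. This is a serious restriction, since a general form of weight at least $4$ is not known to have any ordinary prime. At a non-ordinary prime the $p$-adic $L$-functions are unbounded, and a nonzero unbounded function such as the logarithm can vanish at every character of finite order. Rockwood \cite{Rock} overcame this for certain forms on $\GL_{2n}$ over $\BQ$ that satisfy an analogue of the condition $a_p=0$.

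In this paper we treat forms on $\PGL_2$ with arbitrary Hecke eigenvalues at $p$.

Let $F$ be a number field of degree $d$. Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\BA_F)$ which is cohomological of even weight $(k_\tau)_{\tau:F\to\mathbb{C}}$, that is, with respect to $\bigotimes_\tau \Sym^{k_\tau-2}\otimes\det^{1-k_\tau/2}$. For totally real $F$ this amounts to a Hilbert newform of weight $(k_\tau)$ and trivial central character. Let $\eta$ be a Hecke character of $F$ of finite order. For a Dirichlet character $\chi$ we write $\chi_F$ for the Hecke character of $F$ obtained through the norm. The centre of the functional equation is $s=1/2$.

\begin{conj}\label{conj}
For every prime $p$ we have $L(\pi\otimes\eta\chi_F,\frac12)\neq0$ for all but finitely many primitive Dirichlet characters $\chi$ of $p$-power conductor.
\end{conj}

We prove this folklore conjecture under two hypotheses.\vskip5pt

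\noindent{\bf Hypothesis} (wt). $k_\tau\geq4$ for all $\tau$.\vskip5pt

\noindent{\bf Hypothesis} (spl). The prime $p$ is odd and splits completely in $F$, and $\pi$ and $\eta$ are unramified above $p$.

\begin{thm}\label{thm:main}
If $(\mathrm{wt})$ and $(\mathrm{spl})$ hold, then
$$L(\pi\otimes\eta\chi_F,\tfrac12)\neq0$$
for all but finitely many primitive Dirichlet characters $\chi$ of $p$-power conductor.
\end{thm}

Any finite collection of triples $(F,\pi,\eta)$ satisfies (spl) for a set of primes of positive density. So we obtain a statement with no hypothesis at any finite place.

\begin{cor}\label{cor-a}
Given finitely many triples $(F,\pi,\eta)$ satisfying $(\mathrm{wt})$, there are infinitely many primitive Dirichlet characters $\chi$ for which all the values $L(\pi\otimes\eta\chi_F,\frac12)$ are nonzero.
\end{cor}

Together with base change, the theorem also applies to Artin twists of any dimension.

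\begin{cor}\label{cor-b}
Let $f\in S_k(\Gamma_0(M))$ be a non-CM newform of weight $k\geq4$. Let $F'/\BQ$ be a finite Galois extension which is totally real or CM, and let $\rho$ be a complex representation of $\Gal(F'/\BQ)$. If $p\nmid 2M$ splits completely in $F'$, then $L(f\otimes\rho\otimes\chi,s)$ is holomorphic and nonzero at its centre $s=k/2$ for all but finitely many $\chi$ of $p$-power conductor.
\end{cor}

We describe the proof. Using modular symbols and Wach modules we express the twisted $L$-values, up to nonzero factors, in the form
\begin{equation}\label{eq:intro}
e_\vartheta\big(\mathbf{L}(\vartheta)\big),\qquad \vartheta(x)=\chi(x)x^j .
\end{equation}
Here $\mathbf L$ is a vector of bounded power series, and $e_\vartheta$ is a linear form that depends only on the components of $\pi$ above $p$. This is a version in several variables of the decompositions of Pollack \cite{Pol}, Sprung \cite{Spr} and Lei, Loeffler and Zerbes \cite{LLZ}; see \cite{Lei} for two variables. The values at $s=3/2$ show that $\mathbf L\neq0$.

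The difficulty is that the terms of (\ref{eq:intro}) might cancel for infinitely many $\chi$. Our new ingredient is a zero estimate, Theorem \ref{thm:zero}, which rules this out. The vectors for which cancellation occurs along a given ultrafilter of characters form a subspace over the fraction field of the Iwasawa algebra. Linear independence of roots of unity shows that this subspace descends along Frobenius infinitely often. A limit of the descended subspaces lies in a tensor product of symmetric powers of Wach modules, and there it defines a subrepresentation of $\Gal(\Qpb/\BQ_p^{\rm ab})$. The ambient representation is irreducible, so the subspace is zero.

The argument gives no bound for the number of exceptional characters. It does not prove Conjecture \ref{conj} when some $k_\tau$ is $2$, or at the primes excluded by (spl).

\section*{Notations}

We assume (spl) and fix an isomorphism $\mathbb{C}\cong\Qpb$. The embeddings of $F$ then correspond to the primes above $p$, and we number them $1,\dots,d$. Put $w_i=k_i/2-1$ and $h_i=k_i-1$.

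Let $E$ be a sufficiently large finite extension of $\BQ_p$, with ring of integers $\CO$ and uniformizer $\varpi$. Put $\Lambda=\CO[[X-1]]$, and let $\CK$ be its fraction field. Let $\varphi$ be the substitution $X\mapsto X^p$. Then $1,X,\dots,X^{p-1}$ is a basis of $\Lambda$ over $\varphi(\Lambda)$, and of $\CK$ over $\varphi(\CK)$. A nonzero element of $\CK$ has finitely many zeros and poles in the disc $|X-1|<1$.

For $m\geq1$ put $u_m=\exp(p^m)$, a topological generator of $1+p^m\BZ_p$.

Let $\epsilon:\BA_F^\times/F^\times\to\BZ_p^\times$ be the norm to $\BQ$ followed by the projection of $\BA_\BQ^\times=\BQ^\times\times\mathbb{R}_{>0}\times\widehat{\BZ}^\times$ to $\BZ_p^\times$. For a finite order character $\chi$ of $\BZ_p^\times$ we have $\chi_F=\chi\circ\epsilon$. A {\it critical character of level $n$} is a character $\vartheta(x)=\chi(x)x^j$ of $\BZ_p^\times$, where $\chi$ has conductor $p^n$ with $n\geq2$, and $j$ is an integer with $|j|\leq\min_i w_i$. We extend it by zero to $\BZ_p$.

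We write $G=\PGL_2$, and $\ind$ for compact induction.

\section{Automorphic forms and modular symbols}

\subsection{The local representations at $p$}\label{ss:local}

We fix a prime above $p$ and drop the index $i$. Let $V$ be the algebraic representation $\Sym^{2w}\otimes\det^{-w}$ of $G(\BQ_p)$. We realize it on the polynomials in $E[x]$ of degree at most $2w$, with
$$\big(\mat{y}{b}{0}{1}P\big)(x)=y^wP\Big(\frac{x-b}{y}\Big).$$
The polynomials with coefficients in $\CO$ form a $G(\BZ_p)$-stable lattice $V^\circ$.

The local component $\sigma$ of $\pi$ is generic and unramified. So it is the cokernel of the injective endomorphism $T-\lambda$ of $\ind_{G(\BZ_p)}^{G(\BQ_p)}E$, where $T$ is the adjacency operator of the tree and $\lambda$ is the Hecke eigenvalue. Put $a=p^w\lambda$. Since $p^wT$ acts on cohomology with integral coefficients, $a\in\CO$. The Hecke polynomial is $Y^2-aY+p^h$. Put $\Pi=\sigma\otimes V$.

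Let $v\in\sigma$ be a spherical vector. Its translate $v_{b,n}=\mat{p^n}{b}{0}{1}v$ depends only on the ball $b+p^n\BZ_p$. Let $\LP_n$ be the space of functions $f$ on $\BZ_p$ that are given on each ball $b+p^n\BZ_p$ by a polynomial $P_b\in V$. For such $f$ put
$$\xi_n(f)=p^{nw}\sum_{b\bmod p^n}v_{b,n}\otimes P_b\ \in\Pi .$$
For $n\geq1$ let $\av_n:\LP_n\to\LP_{n-1}$ be the projector that averages the $p$ polynomials occurring in each ball $b+p^{n-1}\BZ_p$. The relation $Tv=\lambda v$ gives
\begin{equation}\label{eq:hecke}
\xi_{n+1}(f)=a\,\xi_n(f)-p^h\,\xi_{n-1}(\av_nf),\qquad f\in\LP_n .
\end{equation}
Over $\Qpb$ the kernel of $\av_n$ has as a basis the functions $\zeta^xx^l$, with $\zeta$ a primitive $p^n$-th root of unity and $0\leq l<h$.

For a critical character $\vartheta$ of level $n$, the function $\vartheta(x)x^w$ lies in the kernel of $\av_n$. Put
$$\xi(\vartheta)=\xi_n(\vartheta(x)x^w)\in\Pi\otimes_E\Qpb .$$
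For $y\in\BZ_p^\times$ we have $\diag(y,1)\xi(\vartheta)=\vartheta(y)^{-1}\xi(\vartheta)$.

The next lemma is a case of a result of Vign\'eras \cite{Vig}.

\begin{lem}\label{lem:lattice}
There is an $\CO$-free $G(\BQ_p)$-stable submodule $\Pi^\circ$ of $\Pi$ which spans $\Pi$, contains $v\otimes V^\circ$, and has a resolution
$$0\to\ind_{J_1}^{G(\BQ_p)}M_1\to\ind_{J_0}^{G(\BQ_p)}M_0\to\Pi^\circ\to0 .$$
Here $J_0,J_1$ are compact open subgroups, and $M_0,M_1$ are free of finite rank over $\CO$.
\end{lem}
\begin{proof}
Since $a\in\CO$, the representation $\Pi$ has a $G(\BQ_p)$-invariant norm. If $a$ is a unit, it embeds in a continuous unitary principal series. Otherwise this is a theorem of Berger and Breuil \cite{BB}; for a Hecke polynomial with a double root see \cite{Pas}. We scale the norm so that $v\otimes V^\circ$ lies in the unit ball.

For a vertex or an edge $s$ of the tree, let $\sigma_s$ be the subspace of $\sigma$ fixed by the pro-$p$ radical of the parahoric subgroup of $s$. By \cite{SS} the oriented chain complex
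$$0\to\bigoplus_{s\ \rm edge}\sigma_s\otimes V\to\bigoplus_{s\ \rm vertex}\sigma_s\otimes V\to\Pi\to0$$
is exact. Replace each $\sigma_s\otimes V$ by its unit ball, and let $\Pi^\circ$ be the image in $\Pi$. A $1$-chain with integral boundary is integral: look at a leaf of its support, remove the adjacent edge, and use induction. This gives the resolution. Finally $\Pi^\circ$ is countably generated and meets each finite-dimensional subspace in a lattice, so it is free.
\end{proof}

For a function $f$ that is analytic on each ball $b+p^n\BZ_p$, let $\|f\|_n$ be the largest absolute value of a coefficient of its expansions in powers of $(x-b)/p^n$. If $f\in\LP_n$ and $\|f\|_n\leq1$, then $\xi_n(f)$ is a sum of translates of elements of $v\otimes V^\circ$. Thus
\begin{equation}\label{eq:int}
f\in\LP_n,\quad\|f\|_n\leq1\quad\Longrightarrow\quad\xi_n(f)\in\Pi^\circ .
\end{equation}

\subsection{A bounded period functional}

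We restore the indices. Put $\mathbf\Pi=\bigotimes_i\Pi_i$, $\mathbf\Pi^\circ=\bigotimes_i\Pi_i^\circ$ and $\mathbf V=\bigotimes_iV_i$. These are representations of $G_p=G(F\otimes\BQ_p)$. Let $\boldsymbol\xi(\vartheta)$ be the tensor product of the $d$ vectors $\xi(\vartheta)$. We call a linear form on $\mathbf\Pi$ (resp. $\Pi_i$) {\it bounded} if it is bounded on $\mathbf\Pi^\circ$ (resp. $\Pi_i^\circ$).

\begin{prop}\label{prop:global}
There is a bounded linear form $\Phi:\mathbf\Pi\to E$ such that, for every critical character $\vartheta=\chi x^j$ with $j\geq0$,
$$\Phi(\boldsymbol\xi(\vartheta))\neq0\quad\Longleftrightarrow\quad L(\pi\otimes\eta\chi_F,\tfrac12+j)\neq0 .$$
\end{prop}

\begin{proof}
We use the cohomology of $p$-arithmetic groups, as Spie\ss\ \cite{Spi} did in weight $2$.

{\it Step 1: the classical period.} Let $F$ have $r_1$ real and $r_2$ complex places, and put $q=r_1+r_2$. Let $S$ be the set of finite places where $\pi$ or $\eta$ ramifies. Choose a pure tensor in the finite part of $\pi$ which is spherical outside $S$, and whose Kirillov function at $\mathfrak l\in S$ is $\eta_{\mathfrak l}^{-1}$ on the units and zero elsewhere. It is fixed by a compact open subgroup $U=U^pG(\CO_F\otimes\BZ_p)$. Let $Y(U)$ be the corresponding locally symmetric space.

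We recall two standard facts. First, the generalized eigenspace of $\pi$ in $H^b_c(Y(U),\mathbf V^*)$, for the Hecke operators at almost all places, is cuspidal and vanishes for $b<q$. In degree $q$ the finite part of $\pi$ occurs once for each character of $\pi_0(G(F_\infty))=\{\pm1\}^{r_1}$ \cite{Har}. Let $\omega\in H^q_c(Y(U),\mathbf V^*)$ be the sum of the $2^{r_1}$ classes attached to our vector. For large $E$ it is defined over $E$.

Second, take the class attached in this way to any Whittaker function $\prod W_{\mathfrak l}$, and contract it with $\bigotimes_ix^{w_i+j}\in\mathbf V$. Integrate the result over the cycle of the torus $\{\diag(y,1)\}$ against $\psi|\cdot|^j$, where $\psi$ is a finite order Hecke character. One obtains a nonzero constant times the value at $s=\frac12+j$ of
\begin{equation}\label{eq:zeta}
\prod_{\mathfrak l\nmid\infty}\int_{F_{\mathfrak l}^\times}W_{\mathfrak l}(\diag(y,1))\,\psi_{\mathfrak l}(y)\,|y|^{s-1/2}\,d^\times y .
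\end{equation}
This is the integral formula of Hida \cite{Hida}; see also \cite{BW}.

{\it Step 2: a bounded lift of $\omega$.} Put $\mathcal S=\pi_0(G(F_\infty))\times G(\BA_F^{p,\infty})/U^p$, and let $\mathrm{St}$ be the group of divisors of degree zero on $\mathbf P^1(F)$. For an $\CO$-free $\CO[G_p]$-module $M$ and $R\in\{\CO,E\}$ put
$$\mathbb H^b(M,R)=H^{b-1}\big(G(F),\mathrm{Hom}_\CO(\BZ[\mathcal S]\otimes\mathrm{St}\otimes M,R)\big).$$
Suppose that $M=\ind_J^{G_p}M_0$, with $J$ compact open and $M_0$ of finite rank. Shapiro's lemma and the Borel--Serre compactification identify $\mathbb H^b(M,E)$ with $H^b_c(Y(U^pJ),M_0^*\otimes E)$. Moreover $\mathbb H^b(M,\CO)\otimes E=\mathbb H^b(M,E)$, because $\mathrm{St}$ has a resolution by finitely generated free modules over any arithmetic subgroup. The tensor product of the resolutions in Lemma \ref{lem:lattice} is a finite resolution of $\mathbf\Pi^\circ$ by finite sums of such modules, and it splits over $\CO$. Hence
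\begin{equation}\label{eq:bounded}
\mathbb H^q(\mathbf\Pi^\circ,\CO)\otimes E=\mathbb H^q(\mathbf\Pi^\circ,E).
\end{equation}

The right side depends only on $\mathbf\Pi$. The Koszul complex of the operators $T_i-\lambda_i$ on $\ind_{G(\CO_F\otimes\BZ_p)}^{G_p}\mathbf V$ is a resolution of $\mathbf\Pi$. It gives a spectral sequence
$$E_1^{l,b}=H^b_c(Y(U),\mathbf V^*)\otimes{\textstyle\bigwedge^l}E^d\ \Longrightarrow\ \mathbb H^{l+b}(\mathbf\Pi^\circ,E),$$
compatible with the Hecke operators away from $p$. The class $\omega$ is killed by $d_1$. It is killed by the higher differentials too, since the eigenspace of $\pi$ vanishes for $b<q$. So $\omega$ lifts to a class $\tilde\omega$ in the group (\ref{eq:bounded}).

Each $v'\in\bigotimes_i\sigma_i$ defines a map $\ind_J^{G_p}\mathbf V\to\mathbf\Pi$ for small $J$. The pullback of $\tilde\omega$ depends $G_p$-equivariantly on $v'$, and equals $\omega$ for the spherical vector. So it is the classical cohomology class attached to $v'$.

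{\it Step 3: evaluation.} Choose a compact open subgroup $U'$ of $(\BA_F^{p,\infty})^\times$ on which $\eta$ is trivial, with $\diag(U',1)\subset U^p$. We take it so small that the group $\mathsf E$ of totally positive global units in $U'$ is isomorphic to $\BZ^{q-1}$. The group of elements of $F^\times$ that are units above $p$ acts on $\pi_0(F_\infty^\times)\times(\BA_F^{p,\infty})^\times/U'$ with stabilizers $\mathsf E$. Let $y$ run over representatives of its finitely many orbits.

Restrict $\tilde\omega$ to $\mathsf E$, evaluate it at $\diag(y,1)\in\mathcal S$ and $(0)-(\infty)\in\mathrm{St}$, and take the cap product with a fixed generator of $H_{q-1}(\mathsf E,\BZ)$. By (\ref{eq:bounded}) the result lies in the $\mathsf E$-coinvariants of the space of bounded forms on $\mathbf\Pi$. Let $\Phi_y$ be a representative. Let $g_y\in G_p$ be $\diag(\epsilon(y)^{-1},1)$ in the first factor and $1$ in the others, and put
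$$\Phi(z)=\sum_y\eta(y)\,\Phi_y(g_yz).$$
This form is bounded. The vector $\boldsymbol\xi(\vartheta)$ is fixed by $\mathsf E$, and
$$\Phi(\boldsymbol\xi(\vartheta))=\sum_y\eta(y)\,\vartheta(\epsilon(y))\,\Phi_y(\boldsymbol\xi(\vartheta)).$$
Up to a nonzero factor this is the period of Step 1 for $\psi=\eta\chi_F$, with the vector $\sum_b\chi(b)v_{b,n}$ at each prime above $p$. In (\ref{eq:zeta}) the factors above $p$ are nonzero multiples of Gauss sums, and the factors in $S$ are nonzero constants. The remaining factors give the partial $L$-function. The omitted Euler factors are finite and nonzero for $\mathrm{Re}(s)\geq\frac12$, so the assertion follows.
\end{proof}

From now on we use only (\ref{eq:hecke}), (\ref{eq:int}) and Proposition \ref{prop:global}. Replacing $\xi_n$ by $(-1)^n\xi_n$ at one prime changes the sign of $a$ in (\ref{eq:hecke}), and preserves the other two statements. So we may assume that
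\begin{equation}\label{eq:sign}
(h_i,a_i^2)=(h_{i'},a_{i'}^2)\quad\Longrightarrow\quad a_i=a_{i'} .
\end{equation}

\section{Wach modules}

We again fix one prime above $p$. Except in Proposition \ref{prop:col}, we assume in this section that $a$ is not a unit.

\subsection{Crystalline representations}

Let $D=Ev_1\oplus Ev_2$ be the filtered $\varphi$-module on which $\varphi$ has the matrix
$$C=\begin{pmatrix}a&-p^h\\1&0\end{pmatrix}^{-1},$$
with $\Fil^{-h}D=D$, $\Fil^{1-h}D=\Fil^0D=Ev_1$ and $\Fil^1D=0$. Its slopes lie strictly between $-h$ and $0$, and $v_1$ is not an eigenvector. So $D=D_{\rm cris}(W)$ for an absolutely irreducible crystalline representation $W=W(h,a)$ of $\Gal(\Qpb/\BQ_p)$, with Hodge--Tate weights $0$ and $h$.

\begin{lem}\label{lem:mono}
Let $W_s=W(h_s,a_s)$ for $1\leq s\leq t$. Suppose that all $a_s$ are nonzero and that the pairs $(h_s,a_s^2)$ are distinct. Then every representation $\bigotimes_s\Sym^{d_s}W_s$ is absolutely irreducible under $\Gal(\Qpb/\BQ_p^{\rm ab})$.
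\end{lem}
\begin{proof}
We work over $\Qpb$. The Zariski closure of the image of $\Gal(\Qpb/\BQ_p)$ in $\GL(W_s)$ is reductive. Suppose that it does not contain $\SL(W_s)$. Then its identity component is a torus, which is not central because $h_s\neq0$. So $W_s\cong W_s\otimes\kappa$ for a nontrivial quadratic character $\kappa$. As $\kappa$ occurs in $\mathrm{End}(W_s)$, it is crystalline and hence unramified. Comparing traces of $\varphi$ gives $a_s=0$, a contradiction.

For $s\neq s'$ the representations $\mathfrak{sl}(W_s)$ and $\mathfrak{sl}(W_{s'})$ are not isomorphic. Indeed, the Hodge--Tate weights of $\mathfrak{sl}(W_s)$ are $0,\pm h_s$, and its trace of $\varphi$ is $a_s^2p^{-h_s}-1$. By Goursat's lemma for simple Lie algebras, the Zariski closure of the image in $\prod_s\GL(W_s)$ contains $\prod_s\SL(W_s)$. The same is then true for the closed commutator subgroup $\Gal(\Qpb/\BQ_p^{\rm ab})$, and the assertion follows.
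\end{proof}

\subsection{Wach modules as spaces of distributions}

Let $\CH\subset E[[Z]]$ be the ring of series that converge on the open unit disc. The Amice transform $\mu\mapsto\int(1+Z)^xd\mu(x)$ identifies $\CH\otimes D$ with the space of $D$-valued distributions on $\BZ_p$. For $u\in\BZ_p^\times$ let $\gamma_u$ be the substitution $1+Z\mapsto(1+Z)^u$, which is the pushforward along $x\mapsto ux$. Let $\varphi$ act by $1+Z\mapsto(1+Z)^p$ on $\CH$ and by $C$ on $D$. We write $C$ for the operator that acts on $D$ alone.

Let $N$ be the Wach module of a Galois stable lattice in $W$. We need the following results of Berger \cite{Be04,Be08}.

\begin{itemize}
\item[(W1)] $N$ is a free $\CO[[Z]]$-submodule of rank two of $\CH\otimes D$, and it generates the $(\varphi,\Gamma)$-module of $W$. The operators $\gamma_u$ give a continuous action of $\BZ_p^\times$ on $N$, which is trivial on $N/ZN$.
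\item[(W2)] $N$ is contained in $\varphi^*N:=\CO[[Z]]\varphi(N)$. Fix a basis $\mathbf n=(n_1,n_2)$ of $N$, and write $\mathbf n=\varphi(\mathbf n)B$ and $\mathbf n=(v_1,v_2)M$. Then $\det B$ is $(\varphi(Z)/Z)^h$ times a unit of $\CO[[Z]]$, and $\det M$ is $(\log(1+Z)/Z)^h$ times a unit of $\CH$.
\item[(W3)] Let $\zeta$ be a primitive $p^n$-th root of unity with $n\geq1$, and put $z=1+Z-\zeta$. The $\Qpb[[z]]$-span of $N$ is
$$\Qpb[[z]]\,C^nv_1+z^h\,\Qpb[[z]]\otimes_E D .$$
\end{itemize}

Put $\rho_n=p^{-1/(p^{n-1}(p-1))}$. Let $|\cdot|_{\rho_n}$ be the supremum norm on the disc $|Z|\leq\rho_n$, extended multiplicatively to meromorphic functions. The following description of $N$ is of the kind used in \cite{BB}.

\begin{lem}\label{lem:char}
An element $\mu\in\CH\otimes D$ lies in $N[1/p]$ if and only if
\begin{enumerate}
\item $\int f\,d\mu\in E\,C^nv_1$ for all $n\geq1$ and all $f\in\ker\av_n$;
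\item $\|\mu\|:=\sup_n|C^{-n}\mu|_{\rho_n}$ is finite.
\end{enumerate}
There is a constant $c$ such that all such $\mu$ with $\|\mu\|\leq1$ lie in $p^{-c}N$.
\end{lem}
\begin{proof}
Condition 1 says that $\mu$ lies in the module of (W3) at each $\zeta\neq1$. So it holds if and only if $M^{-1}\mu$ is holomorphic on the open disc. By (W2),
$$C^{-n}M=\varphi^n(M)\cdot\varphi^{n-1}(B)\cdots\varphi(B)B .$$
We have $|\varphi^n(Z)|_{\rho_n}=p^{-p/(p-1)}$, and $M$ is invertible on the closed disc of this radius. The product $\varphi^{n-1}(B)\cdots B$ is integral, and its determinant is a unit times $(\varphi^n(Z)/Z)^h$. Hence $C^{-n}M$ and its inverse are bounded for $|\cdot|_{\rho_n}$, uniformly in $n$. So $\|\mu\|$ is comparable to $\sup_n|M^{-1}\mu|_{\rho_n}$, which proves the lemma.
\end{proof}

\subsection{Structures over the Iwasawa algebra}

For $m\geq1$ put $N_m=(1+Z)\varphi^m(N)$. Its elements are distributions supported on $1+p^m\BZ_p$. We let $X$ act on $N_m$ by the operator $X_m=u_m^{-w}\gamma_{u_m}$. Note that $X_m^p=X_{m+1}$. Put $\mathbf b_m=(1+Z)\varphi^m(\mathbf n)$.

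\begin{lem}\label{lem:basis}
\begin{enumerate}
\item $N_m$ is a free $\Lambda$-module with basis $\mathbf b_m$.
\item There is a matrix $B_m\in M_2(\Lambda)$ with $\det B_m\neq0$ such that $\mathbf b_m=\mathbf b_{m+1}B_m(X_m)$.
\item Identify $\Lambda$ with $\CO[[Z]]$ by $X=1+Z$. Then $B_m\to B$ for the topology of the maximal ideal $\mathfrak m$.
\end{enumerate}
\end{lem}
Assertion 1 is a variant of a theorem of Berger recorded in \cite{LLZ}.

\begin{proof}
Under the bijection $N\to N_m$, $\mu\mapsto(1+Z)\varphi^m(\mu)$, the operator $X_m$ corresponds to
$$Y_m=u_m^{-w}(1+Z)^{c_m}\gamma_{u_m},\qquad c_m=(u_m-1)/p^m .$$
We have $c_m\equiv1\pmod p$ and $c_m\to1$.

Write $\gamma_u(\mathbf n)\equiv\mathbf n(1+ZA_u)\pmod{Z^2}$ with $A_u\in M_2(\CO)$. Since $\gamma_u$ commutes with $\gamma_{-1}$, we get $2A_u=(1-u)A_{-1}$. So $A_{u_m}\equiv0\pmod p$. Also $\gamma_{u_m}(Z)\equiv Z\pmod{(p,Z^3)}$, as $p$ is odd. Therefore $Y_m-1$ acts as multiplication by $Z$ on the graded module of $N/\varpi N$ for the $Z$-adic filtration. The map $\Lambda^2\to N$ defined by $Y_m$ and $\mathbf n$ is thus bijective modulo $\varpi$, and hence bijective. This proves 1.

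We have
$$\varphi^*N=\bigoplus_{l=0}^{p-1}(1+Z)^l\varphi(N)=\bigoplus_{l=0}^{p-1}Y_m^l\varphi(N),\qquad Y_m^p\varphi=\varphi Y_{m+1}.$$
So, by 1, $\varphi(\mathbf n)$ is a $\Lambda$-basis of $\varphi^*N$ for the action of $Y_m$. Let $B_m$ be the matrix of the inclusion $N\subset\varphi^*N$ in the bases $\mathbf n$ and $\varphi(\mathbf n)$. This proves 2.

Fix $r$. For large $m$ the operator $Y_m$ acts on the finite module $\varphi^*N/\mathfrak m^r\varphi^*N$ as multiplication by $1+Z$. Then $B_m\equiv B\pmod{\mathfrak m^r}$, which proves 3.
\end{proof}

Let $\vartheta$ be a critical character of level $n>m$. For $\mu=(1+Z)\varphi^m(\mu')\in N_m$ we have
$$\int\vartheta(x)x^w\,d\mu=C^m\int\vartheta(1+p^mx)(1+p^mx)^w\,d\mu' .$$
The last integrand lies in the kernel of $\av_{n-m}$. So the integral on the left is a multiple of $C^nv_1$, by Lemma \ref{lem:char}. We define a row vector $e_{\vartheta,m}\in\Qpb^{\,2}$ by
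$$\int\vartheta(x)x^w\,d\mathbf b_m=C^nv_1\cdot e_{\vartheta,m}.$$
Applying $X_m$ to a distribution multiplies the integral by $\vartheta(u_m)$. Hence
\begin{equation}\label{eq:recursion}
e_{\vartheta,m}=e_{\vartheta,m+1}\,B_m(\vartheta(u_m))\qquad(n>m+1).
\end{equation}
If $\vartheta=\chi$ has finite order, its values on $1+p^m\BZ_p$ are powers of $\chi(u_m)$. So
\begin{equation}\label{eq:field}
e_{\chi,m}\ \text{ has entries in }\ E(\chi(u_m)).
\end{equation}

\subsection{Coleman maps}

Fix a character $\delta$ of $\mu_{p-1}\subset\BZ_p^\times$ and a parity. Let $\mathfrak X$ be the set of critical characters that restrict to $\delta$ and whose level has this parity. We say that $a$ is {\it generic} if it is neither a unit nor zero. Put $r=2$ if $a$ is generic, and $r=1$ otherwise.

\begin{prop}\label{prop:col}
There are nonzero row vectors $e_\vartheta\in\Qpb^{\,r}$ for $\vartheta\in\mathfrak X$, and a linear map $\Col$ from the bounded forms on $\Pi$ to $\Lambda[1/p]^r$, with the following properties.
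\begin{enumerate}
\item There is a constant $c$ such that $\Col(\Psi)\in p^{-c}\Lambda^r$ whenever $\Psi(\Pi^\circ)\subset\CO$.
\item $\Psi(\xi(\vartheta))=e_\vartheta\cdot\Col(\Psi)(\vartheta(u_1))$ for all $\vartheta\in\mathfrak X$.
\item If $a$ is generic, then $e_\vartheta=e_{\vartheta,1}$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $\Psi(\Pi^\circ)\subset\CO$, and put $\nu_n=\Psi\circ\xi_n$. For $f\in\LP_n$, (\ref{eq:int}) gives
\begin{equation}\label{eq:nu}
|\nu_n(f)|\leq\|f\|_n,\qquad|\nu_{n-1}(\av_nf)|\leq p^h\|f\|_n .
\end{equation}

First let $a$ be a unit. Let $\alpha$ be the unit root of the Hecke polynomial and $\beta$ the other root. By (\ref{eq:hecke}) the expression $\alpha^{-n}(\nu_n(f)-\beta\nu_{n-1}(\av_nf))$ does not depend on $n$. By (\ref{eq:nu}) it is the integral of $f$ against a measure $\mu$, bounded independently of $\Psi$. We take $e_\vartheta=\alpha^n$ and
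$$\Col(\Psi)=\int_{\BZ_p^\times}\delta(x)\,x^w\,X^{\log(x)/p}\,d\mu ,$$
where $\delta$ is extended trivially to $1+p\BZ_p$.

Now let $a$ be a non-unit. By (\ref{eq:hecke}),
\begin{equation}\label{eq:mu}
\mu(f)=C^n\big(\nu_n(f)\,v_1+\nu_{n-1}(\av_nf)\,v_2\big),\qquad f\in\LP_n,
\end{equation}
does not depend on $n$. We extend $\mu$ by the argument of Amice--V\'elu and Vishik. Let $f$ be analytic on the balls of radius $p^{-n}$. For $l\geq n$ let $f_l\in\LP_l$ consist of the Taylor polynomials of degree less than $h$ of $f$ at $0,\dots,p^l-1$. Then $\|f_{l+1}-f_l\|_{l+1}\leq p^{-h(l-n)}\|f\|_n$. Also $(p^hC)^l\to0$, since the slopes of $C$ exceed $-h$. By (\ref{eq:nu}) the limit $\mu(f)=\lim\mu(f_l)$ exists, and $|C^{-n}\mu(f)|\leq c'\|f\|_n$ with $c'$ independent of $n$ and $\Psi$.

For $|z|\leq\rho_n$ we have $\|(1+z)^x\|_n=1$. So $\|\mu\|\leq c'$. By (\ref{eq:mu}), $\mu$ satisfies condition 1 of Lemma \ref{lem:char}. Hence $\mu\in p^{-c}N$ with $c$ independent of $\Psi$.

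Restriction of distributions to $1+p\BZ_p$ maps $\varphi^*N$, and therefore $N$, into $N_1$. Define
$$\mathrm{pr}:N\to N_1,\qquad\mathrm{pr}(\mu)=\sum_{u\in\mu_{p-1}}\delta(u)u^w\,(\gamma_u^{-1}\mu)\big|_{1+p\BZ_p}.$$
This map preserves the integral of $\vartheta(x)x^w$ for every $\vartheta\in\mathfrak X$. Let $\Col(\Psi)$ be the coordinate vector of $\mathrm{pr}(\mu)$ in the basis $\mathbf b_1$. Then 1 holds with $r=2$, and (\ref{eq:mu}) gives 2 with $e_\vartheta=e_{\vartheta,1}$.

We check that $e_{\vartheta,1}\neq0$. By (W3) and the Chinese remainder theorem, the linear forms $\mu\mapsto\int\zeta^xx^ld\mu$ on $N$ are linearly independent over $\Qpb$. Here $\zeta$ runs over the primitive $p^n$-th roots of unity, and $0\leq l<h$. The function $\vartheta(x)x^w$ is a nonzero combination of the functions $\zeta^xx^l$. So its integral against some $\mu\in N$, and hence against $\mathrm{pr}(\mu)$, is nonzero. This finishes the generic case.

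Finally let $a=0$. The involution $\diag(1,-1)$ of $D$ anticommutes with $C$. By Lemma \ref{lem:char} it preserves $N[1/p]$, and hence $N_1[1/p]$. Both eigenspaces are nonzero, since $\det M\neq0$. So both are free of rank one over the principal ideal domain $\Lambda[1/p]$. The vector $C^nv_1$ has eigenvalue $(-1)^n$, so the integral of $\vartheta(x)x^w$ vanishes on the opposite eigenspace. As the parity of $n$ is fixed, we may keep only the coordinate of $\mathrm{pr}(\mu)$ in the $(-1)^n$-eigenspace. This gives the assertion with $r=1$.
\end{proof}

\section{A zero estimate at roots of unity}

Let $(h_s,a_s)$, $1\leq s\leq t$, be pairs with $a_s$ generic, such that the $(h_s,a_s^2)$ are distinct. Fix positive integers $d_s$ and put
$$\CE=\bigotimes_s\Sym^{d_s}(E^2),\qquad\mathbf W=\bigotimes_s\Sym^{d_s}W(h_s,a_s).$$
We view symmetric powers as quotients of tensor powers. The matrices $B$ and $B_m$ attached to the $t$ pairs induce endomorphisms $Q$ and $Q_m$ of $\CE\otimes_E\CK$. In the monomial basis they have entries in $\Lambda$ and nonzero determinants. We have $Q_m\to Q$, and $\det Q$ is nonzero modulo $\varpi$ by (W2).

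In the same way the row vectors $e_{\vartheta,m}$ induce a linear form $\mathbf e_{\vartheta,m}$ on $\CE\otimes_E\Qpb$. It satisfies (\ref{eq:recursion}), with $Q_m$ in place of $B_m$, and (\ref{eq:field}). By Proposition \ref{prop:col}, $\mathbf e_{\vartheta,1}\neq0$.

\subsection{Descent along Frobenius}

\begin{prop}\label{prop:chain}
Let $R_m$, $m\geq1$, be $\CK$-subspaces of $\CE\otimes\CK$ with
$$Q_mR_m=\CK\cdot\varphi(R_{m+1})\quad\text{for all }m.$$
Then $R_1$ is $0$ or $\CE\otimes\CK$.
\end{prop}
\begin{proof}
All $R_m$ have the same dimension $g$. Suppose that $g>0$.

{\it Step 1: passage to the limit.} For a vector $z$ over $\Lambda$, let $\ord(z)$ be the least order of vanishing at $X=1$ of its coordinates modulo $\varpi$. Then $\ord(\varphi(z))=p\,\ord(z)$. Using the adjugate matrix we see that $\ord(Az)\leq\ord(z)+\ord(\det A)$ for any square matrix $A$ over $\Lambda$.

The ring $\Lambda$ is factorial. Let $z_m$ be a Pl\"ucker vector of $R_m$ whose coordinates lie in $\Lambda$ and have no common prime factor. Then $\ord(z_m)$ is finite. The coordinates of $\varphi(z_m)$ also have no common prime factor, since $\Lambda$ is finite and free over $\varphi(\Lambda)$. Hence
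$$\big({\textstyle\bigwedge^g}Q_m\big)z_m=\beta_m\,\varphi(z_{m+1})\qquad\text{with }\beta_m\in\Lambda .$$
For large $m$ we have $\ord(\det Q_m)=\ord(\det Q)<\infty$. So $p\,\ord(z_{m+1})\leq\ord(z_m)+c$ for large $m$, with $c$ constant. Thus $\ord(z_m)$ is bounded.

Since $\Lambda$ is compact, there is a sequence $m_\nu\to\infty$ such that $z_{m_\nu+l}$ and $\beta_{m_\nu+l}$ converge for every $l\geq0$. The limit of $z_{m_\nu+l}$ is nonzero, as the orders are bounded, and it satisfies the Pl\"ucker relations. So it defines a subspace $R'_l$ of dimension $g$. Passing to the limit in the displayed relation gives
\begin{equation}\label{eq:stationary}
QR'_l=\CK\cdot\varphi(R'_{l+1})\qquad(l\geq0).
\end{equation}

{\it Step 2: the limit comes from a subrepresentation.} Through the bases $\mathbf n$ we identify $\CE\otimes\CK$ with the tensor product of the symmetric powers of the Wach modules, extended to $\CK$. Its Frobenius is $z\mapsto Q^{-1}\varphi(z)$. So (\ref{eq:stationary}) says that, for every $l$, the space $R'_0$ is spanned by vectors in the image of the $l$-th power of Frobenius.

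Let $\mathbf B$ be Fontaine's field, the fraction field of the Cohen ring of $\mathbb F_p((Z))^{\rm sep}$. Let $E_0$ be the maximal unramified subfield of $E$, and put $\phi=\varphi^{[E_0:\BQ_p]}$. Then $\phi$ acts on the field $\mathbf B_E=E\otimes_{E_0}\mathbf B$. By (W1) and \cite{Fon} there is an isomorphism
$$(\CE\otimes\CK)\otimes_\CK\mathbf B_E\cong\mathbf W\otimes_E\mathbf B_E .$$
It is compatible with $\phi$, which acts trivially on $\mathbf W$. It is also compatible with $H=\Gal(\Qpb/\BQ_p^{\rm ab})$, which acts trivially on $\CE\otimes\CK$.

Consider the reduced row echelon basis of $R'_0\otimes\mathbf B_E$ with respect to a basis of $\mathbf W$. By its uniqueness, its entries lie in the subfield $\phi^l(\mathbf B_E)$ for every $l$. Now an element of $\mathbb F_p((Z))^{\rm sep}$ that is a $p^l$-th power for all $l$ lies in $\overline{\mathbb F}_p$. Subtracting Teichm\"uller lifts and dividing by $p$ repeatedly, we find that $\bigcap_l\varphi^l(\mathbf B)$ is the completion of $\BQ_p^{\rm ur}$. So the entries lie in the completed maximal unramified extension $\breve E$ of $E$.

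Thus $R'_0\otimes\mathbf B_E$ comes from a subspace of $\mathbf W\otimes\breve E$ of dimension $g$. This subspace is stable under $H$, and $H$ acts trivially on $\breve E$. By Lemma \ref{lem:mono}, $g=\dim\mathbf W$.
\end{proof}

\subsection{The zero estimate}

\begin{thm}\label{thm:zero}
Let $\mathbf L$ be a nonzero element of $\CE\otimes\CK$. Then
$$\mathbf e_{\chi,1}\big(\mathbf L(\chi(u_1))\big)\neq0$$
for all but finitely many finite order characters $\chi$ of $\BZ_p^\times$.
\end{thm}
\begin{proof}
Suppose that the expression vanishes on an infinite set of characters. Choose a non-principal ultrafilter $\CU$ on this set. The conductors tend to infinity along $\CU$. For $m\geq1$ put
$$R_m=\big\{z\in\CE\otimes\CK:\ \mathbf e_{\chi,m}\big(z(\chi(u_m))\big)=0\text{ for $\CU$-almost all }\chi\big\}.$$
This is a $\CK$-subspace, because an element of $\CK$ has finitely many poles. The space $R_1$ contains $\mathbf L$. It does not contain all of a basis of $\CE$, since $\mathbf e_{\chi,1}\neq0$.

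Let $z\in\CE\otimes\CK$, and write
$$Q_mz=\sum_{l=0}^{p-1}X^l\varphi(z_l),\qquad z_l\in\CE\otimes\CK .$$
Let $\chi$ have large conductor and put $\zeta=\chi(u_m)$, so that $\zeta^p=\chi(u_{m+1})$. By (\ref{eq:recursion}),
$$\mathbf e_{\chi,m}(z(\zeta))=\sum_{l=0}^{p-1}\zeta^l\,\mathbf e_{\chi,m+1}\big(z_l(\zeta^p)\big).$$
By (\ref{eq:field}) the coefficients of the $\zeta^l$ lie in $E(\zeta^p)$. For large conductor $[E(\zeta):E(\zeta^p)]=p$. So the left side vanishes if and only if all $p$ coefficients vanish. Hence $z\in R_m$ if and only if all $z_l$ lie in $R_{m+1}$. In other words, $Q_mR_m=\CK\cdot\varphi(R_{m+1})$. This contradicts Proposition \ref{prop:chain}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

There are finitely many choices of $\delta$ and of the parity. So it suffices to treat the finite order characters in one set $\mathfrak X$. Let $\Phi$ be as in Proposition \ref{prop:global}. Let $r(i)$, $e_{i,\vartheta}$ and $\Col_i$ be given by Proposition \ref{prop:col} at the $i$-th prime. At primes with the same pair $(h,a)$ we use the same Wach module and the same basis $\mathbf n$.

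\begin{lem}\label{lem:multi}
There is an element $\widetilde{\mathbf L}$ of $\CO[[X_1-1,\dots,X_d-1]]\otimes_\CO\bigotimes_iE^{r(i)}$ such that
$$\Phi(\boldsymbol\xi(\vartheta))=\Big(\bigotimes_ie_{i,\vartheta}\Big)\Big(\widetilde{\mathbf L}\big(\vartheta(u_1),\dots,\vartheta(u_1)\big)\Big)\qquad\text{for all }\vartheta\in\mathfrak X .$$
Here $X_1,\dots,X_d$ denote independent variables.
\end{lem}
\begin{proof}
We prove this for every bounded form by induction on the number of factors, together with a bound for the denominators that depends only on the bound of the form. For $y\in\bigotimes_{i>1}\Pi_i$ apply $\Col_1$ to the bounded form $\Phi(\,\cdot\otimes y)$. Each Taylor coefficient of each coordinate of the result is a linear form in $y$. By Proposition \ref{prop:col} these forms are bounded on $\bigotimes_{i>1}\Pi_i^\circ$, with a common bound. Apply the inductive hypothesis to each of them, and use the resulting series as the coefficients of the powers of $X_1-1$. All coefficients are bounded and $|\vartheta(u_1)-1|<1$. So we may evaluate one variable at a time, which gives the formula.
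\end{proof}

Let $(h_s,a_s)$, $1\leq s\leq t$, be the distinct pairs $(h_i,a_i)$ with $a_i$ generic, and let $d_s$ be their multiplicities. By (\ref{eq:sign}) the pairs $(h_s,a_s^2)$ are distinct. Let $\CE$ be as in the previous section; it is $E$ if $t=0$.

Primes with the same generic pair have the same vector $e_{i,\vartheta}$, and at the non-generic primes $e_{i,\vartheta}$ is a nonzero scalar. So $\bigotimes_ie_{i,\vartheta}$ factors through the quotient map $\bigotimes_iE^{r(i)}\to\CE$, and induces a nonzero multiple of $\mathbf e_{\vartheta,1}$. Let $\mathbf L\in\CE\otimes\CK$ be the image of $\widetilde{\mathbf L}(X,\dots,X)$. For $\vartheta=\chi x^j\in\mathfrak X$ with $j\geq0$, Proposition \ref{prop:global} and Lemma \ref{lem:multi} give
\begin{equation}\label{eq:final}
L(\pi\otimes\eta\chi_F,\tfrac12+j)\neq0\quad\Longleftrightarrow\quad\mathbf e_{\vartheta,1}\big(\mathbf L(\vartheta(u_1))\big)\neq0 .
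\end{equation}

By (wt) all $w_i$ are at least $1$. So $\mathfrak X$ contains characters with $j=1$. The Euler product of $L(\pi\otimes\eta\chi_F,s)$ converges absolutely for $\mathrm{Re}(s)>1$, so its value at $3/2$ is nonzero. By (\ref{eq:final}), $\mathbf L\neq0$.

Now take $j=0$. By Theorem \ref{thm:zero} the right side of (\ref{eq:final}) holds for all but finitely many $\chi\in\mathfrak X$. When $t=0$ this is just the Weierstrass preparation theorem. Theorem \ref{thm:main} follows.\qed

\section{Examples}

\noindent{\it Proof of Corollary \ref{cor-b}.} By Brauer's theorem $\rho=\sum_\nu m_\nu\,\mathrm{Ind}_{F_\nu}^\BQ\eta_\nu$. Here $m_\nu\in\BZ$, the $F_\nu$ are subfields of $F'$, and $\eta_\nu$ is a character of $\Gal(F'/F_\nu)$. Each $F_\nu$ is totally real or CM.

Dieulefait \cite{Die} proved that a newform of weight at least $2$ has a base change to every totally real field. Together with quadratic base change, this gives a base change $\pi_\nu$ of $f$ to $F_\nu$. It is cuspidal, because $f$ is not of CM type. It has trivial central character, is cohomological of parallel weight $k$, and is unramified above $p$. So $(F_\nu,\pi_\nu,\eta_\nu)$ satisfies (wt) and (spl). With compatible normalizations of $\chi$ we have
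$$L(f\otimes\rho\otimes\chi,s)=\prod_\nu L\big(\pi_\nu\otimes\eta_\nu\chi_{F_\nu},\,s-\tfrac{k-1}{2}\big)^{m_\nu}.$$
The $L$-functions on the right are entire. By Theorem \ref{thm:main} they are all nonzero at $s=k/2$ for all but finitely many $\chi$.\qed\vskip10pt

Take for $f$ the discriminant form $\Delta$ of weight $12$, and $p=7$. Since $\tau(7)=-7\cdot2392$, the roots of the Hecke polynomial have valuations $1$ and $10$. Let $F$ be a totally real or CM field in which $7$ splits completely. The base change of $\Delta$ to $F$ is non-ordinary at every prime above $7$, and its Hecke eigenvalues there are nonzero. So neither the ordinary argument nor the plus/minus decomposition applies. Theorem \ref{thm:main} shows that its central value is nonzero for all but finitely many twists of $7$-power conductor. In this case $t=1$ and $\CE=\Sym^d(E^2)$.

For instance, let $F=\BQ(\sqrt{-3})$, and let $\eta$ be a cubic character that cuts out $F(\sqrt[3]{2})$. Let $\rho$ be the two-dimensional irreducible representation of the Galois group of $x^3-2$. Then the $L$-function $L(\Delta\otimes\rho\otimes\chi,s)$, of degree $4$, is nonzero at $s=6$ for all but finitely many $\chi$ of $7$-power conductor.

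\begin{rem}
The passage to symmetric powers cannot be omitted. If two primes have the same generic pair $(h,a)$, then $e_{\chi,1}\otimes e_{\chi,1}$ kills the alternating tensor for every $\chi$. So the zero estimate is false for the full tensor product. The proof succeeds because the non-central values are also computed by symmetric linear forms, and therefore show that $\widetilde{\mathbf L}(X,\dots,X)$ has nonzero image in $\CE\otimes\CK$.
\end{rem}

\end{document}
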